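\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate,hyperref}

\def\R{\mathbb R}
\def\D{\mathcal D}
\def\ve{\varepsilon}
\def\bi{\mathbf i}
\def\bj{\mathbf j}
\def\be{\mathbf e}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\inte}{\operatorname{int}}

\theoremstyle{plain}
\newtheorem{theo}{\bf Theorem}[section]
\newtheorem{lemm}[theo]{\bf Lemma}
\newtheorem{prop}[theo]{\bf Proposition}
\newtheorem{coro}[theo]{\bf Corollary}
\newtheorem*{mthm}{\bf Main Theorem}
\theoremstyle{remark}
\newtheorem{exem}[theo]{\bf Example}
\newtheorem{defi}[theo]{\bf Definition}

\title[On the measure of Newhouse intervals]{On the Lebesgue measure of Newhouse intervals in the H\'enon family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, outside a set of parameters whose Lebesgue measure tends to zero with the Jacobian, a real H\'enon map is either uniformly hyperbolic or has a $C^2$-robust homoclinic tangency. The union of the Newhouse intervals converges in measure to the set of stochastic parameters of the quadratic family.
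\end{abstract}
\maketitle

\section*{Introduction}
A conjecture of Palis~\cite{Pa00} proposes that two phenomena account for a dense set of surface diffeomorphisms: uniform hyperbolicity and homoclinic tangencies. Pujals and Sambarino~\cite{PS00} established it in the $C^1$-topology. In the $C^2$-topology both phenomena fill open sets. Indeed, Newhouse~\cite{Ne70,Ne74,Ne79} constructed \emph{wild} hyperbolic sets, whose tangencies survive all small perturbations and which generically produce infinitely many sinks. Any nondegenerate unfolding of a dissipative tangency contains intervals of such maps, the \emph{Newhouse intervals} (see~\cite{Ro83,PT93}). For a given family, the dichotomy thus leads to a question about measure:
\begin{quote}
\textit{Do the hyperbolic parameters and the Newhouse intervals together cover most of the parameter line?}
\end{quote}

The question has been studied near a first tangency of a horseshoe. If the horseshoe has dimension less than one, Palis and Takens showed that hyperbolicity has full density at the bifurcation (see~\cite{PT93}). If the dimension is greater than one, this typically fails~\cite{PY94}, and Moreira and Yoccoz~\cite{MY10} proved that hyperbolicity and persistent tangencies together have full density. Their theorem concerns typical diffeomorphisms and does not apply to a prescribed family. Among conservative maps, Duarte~\cite{Du94} showed that the standard map has persistent tangencies for all large parameters. There both the stable and the unstable Cantor sets are thick.

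The H\'enon family with small Jacobian $b$ is at the opposite extreme, since its unstable Cantor sets become infinitely thin as $b\to0$. At $b=0$ hyperbolicity is dense~\cite{GS97,Ly97}, although the non-hyperbolic parameters have positive measure~\cite{Ja81}. For small $b\neq 0$, Kiriki, Li and Soma~\cite{KLS10} verified that Newhouse intervals exist. Berger and De Simoi~\cite{BDS} constructed them by pairing a horseshoe whose thickness is a power of $b$ with a much thicker one, found very near the end of a renormalization window. The strange attractors of Benedicks and Carleson~\cite{BC91,MV93} are limits of maps with homoclinic tangencies, as proved by Ures~\cite{Ur95}, and so they lie in the closure of the Newhouse intervals (see also~\cite{BP}). To our knowledge, it was not known whether the measure of the Newhouse intervals stays away from zero as $b\to 0$.

Here we answer the question affirmatively for the H\'enon family, and for every H\'enon-like family, in the limit of small Jacobian. The Newhouse intervals turn out to be asymptotically as large as possible: they converge in measure to the whole set of non-hyperbolic quadratic parameters.

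As in~\cite{Ne79,BDS}, we intersect a thin Cantor set with a very thick one. The thin one has thickness at least a fixed power of $b$. The thick one consists of the orbits which avoid a critical region whose size is a much higher power of $b$. At this resolution there is only a bounded number of critical points, and they need to be followed only for a time of order $\log(1/|b|)$. We control them with binding periods and contracting directions, two tools due to Benedicks and Carleson (see also~\cite{MV93,WY01}). The Gap Lemma is replaced by a selection procedure in the spirit of Schmidt's game~\cite{Sc66}.

Section~\ref{s_statement} states the Main Theorem and reduces it to a local proposition, which is proved in Section~\ref{s_proof}. Three geometric lemmas are deferred to Appendix~\ref{s_app}.

\section{Statement of the Main Theorem}\label{s_statement}
\subsection{Main definitions}
Put $Q_a(x)=x^2+a$ and $c_n=c_n(a)=Q_a^n(0)$. Let $\mathcal R$ be the set of $a\in[-2,1/4]$ for which $Q_a$ has a hyperbolic attracting cycle, and let $\mathcal S=[-2,1/4]\setminus\mathcal R$. By~\cite{Ja81,Ly02}, $\Leb\mathcal S>0$ and almost every parameter of $\mathcal S$ is stochastic.

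We endow $\R^2$ with the maximum norm and its standard basis $(\be_1,\be_2)$. We put $B=[-3,3]^2$, and $\|h\|_{C^2}$ denotes the largest modulus on $B$ of the partial derivatives of $h$ of order at most $2$. A constant $A\ge 20$ is fixed once and for all.

\begin{defi}[H\'enon-like maps]
A $C^2$-diffeomorphism $g$ of $\R^2$ is \emph{$(a,\beta)$-H\'enon-like} if $g(x,y)=(Q_a(x),0)+h(x,y)$, where $h=(h_1,h_2)$ and, on $B$,
\[
\|h\|_{C^2}<\beta,\quad |\partial_yh_1|>\beta/A,\quad |\det Dg|>\beta^2/A,\quad \big\|D\log|\det Dg|\big\|<A .
\]
A $C^2$-family $(f_a)_{a\in(-3,1)}$ is \emph{$\beta$-H\'enon-like} if each $f_a$ is $(a,\beta)$-H\'enon-like and the first bound also holds for the derivatives involving $a$.
\end{defi}

\begin{exem}
For $b\ne0$, rescaling $y$ by $\sqrt{|b|}$ conjugates the H\'enon map $H_{ab}(x,y)=(x^2+a+y,bx)$ to $(x^2+a+\sqrt{|b|}\,y,\pm\sqrt{|b|}\,x)$. This family is $4\sqrt{|b|}$-H\'enon-like. For $a\in[-2,1/4]$ and $b$ small, all its bounded full orbits lie in $B$.
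\end{exem}

We consider only orbits contained in $B$. A map is \emph{hyperbolic} if the chain recurrent set of its restriction to the maximal invariant subset of $B$ is hyperbolic.

\begin{defi}
A transitive hyperbolic set $\Lambda$ of $f$ is \emph{wild} if, for every $g$ which is $C^2$-close to $f$, a stable manifold of the continuation $\Lambda(g)$ has a quadratic tangency with an unstable manifold of $\Lambda(g)$.

A \emph{Newhouse interval} of $(f_a)_a$ is an open interval in which every $f_a$ has a wild set and in which, at a dense set of parameters, a quadratic homoclinic tangency of a periodic orbit is unfolded with nonzero speed.
\end{defi}

We denote by $\mathcal H$ the set of hyperbolic parameters in $[-2,1/4]$, and by $\mathcal W$ the part of $[-2,1/4]$ covered by Newhouse intervals. These sets are disjoint, because the orbits of tangency of a wild set are chain recurrent.

\subsection{Main results}
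\begin{mthm}
For every $\epsilon>0$ there is $\beta_0>0$ such that every $\beta$-H\'enon-like family with $\beta<\beta_0$ satisfies
\[
\Leb(\mathcal R\setminus\mathcal H)<\epsilon\qquad\text{and}\qquad\Leb(\mathcal S\setminus\mathcal W)<\epsilon .
\]
\end{mthm}

\begin{coro}\label{c_henon}
Let $\mathcal H_b$ and $\mathcal W_b$ be the above sets for the family $(H_{ab})_a$.
\begin{enumerate}[(i)]
\item As $b\to0$, we have $\Leb(\mathcal H_b\cup\mathcal W_b)\to9/4$ and $\Leb(\mathcal W_b\,\triangle\,\mathcal S)\to0$.
\item The closure of the set of $a\in[-2,1/4]$ for which $H_{ab}$ has infinitely many sinks has measure tending to $\Leb\mathcal S>0$.
\item For almost every $a\in\mathcal S$, the value $b=0$ is a Lebesgue density point of the set of $b$ for which $H_{ab}$ has a wild set.
\end{enumerate}
\end{coro}

By (i), any set of non-hyperbolic parameters in $[-2,1/4]$, for instance that of Benedicks and Carleson, is contained in $\mathcal W_b$ up to a set whose measure tends to zero.

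Here is what we need about the quadratic family. We write $I_a$ for the interval of points with bounded $Q_a$-orbit.

\begin{theo}[\cite{Ly02,AM05,NS98,Le02}]\label{t_1d}
For almost every $a\in\mathcal S$, the map $Q_a$ is finitely renormalizable, all its cycles are repelling, $0$ is recurrent, and there is an integer $k\ge1$ such that for all $n\ge1$:
\begin{enumerate}[(i)]
\item $|DQ_a^n(a)|\ge e^{n/k}/k$ and $|c_n|\ge 1/(kn^2)$;
\item every interval of monotonicity of $Q_a^n|I_a$ has length at most $ke^{-n/k}$;
\item the sum $\mathcal T(a):=\sum_{j\ge0}1/DQ^j_a(a)$ satisfies $|\mathcal T(a)|\ge1/k$.
\end{enumerate}
\end{theo}
Finite renormalizability is due to Lyubich. Recurrence and (i) are Theorems A and B of Avila and Moreira. The Collet--Eckmann condition in (i) implies (ii) by Nowicki and Sands, and (iii) by Levin. Let $\mathcal A_k$ be the Borel set of parameters satisfying all these conclusions for a given $k$. The Main Theorem follows from a local statement.

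\begin{prop}\label{p_local}
Every $a_0\in\mathcal A_k$ has a neighborhood $U$ such that, for some $C>0$ and all small $\beta$, every $\beta$-H\'enon-like family satisfies
\[
\Leb\big((\mathcal A_k\cap U)\setminus\mathcal W\big)\le C\,|\log\beta|^{-3}.
\]
\end{prop}

\begin{proof}[Proof of the Main Theorem]
Finitely many of the sets $\mathcal A_k\cap U$ cover $\mathcal S$ up to measure $\epsilon/2$. This gives the second inequality.

The first one is classical. For $a\in\mathcal R$ the map $Q_a$ is hyperbolic~\cite{MS93}. So there is $T$ such that every $x\in[-3,3]$ has one of three properties: it leaves $[-3,3]$ by time $T$; or $Q_a^T(x)$ lies in a small trapping neighborhood of the attracting cycle; or $|DQ_a^T(x)|>2$. These conditions are open. Hence for $\beta$ small, uniformly on compact subsets of $\mathcal R$, the map $f_a$ has a sink, and along all full orbits in $B$ outside its basin, $Df_a^T$ preserves and expands a horizontal cone. As $f_a$ contracts area, these orbits form a hyperbolic set. Thus $a\in\mathcal H$.
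\end{proof}

\begin{proof}[Proof of Corollary~\ref{c_henon}]
Item (i) is immediate. A dissipative quadratic tangency unfolded with nonzero speed is accumulated by intervals of parameters with sinks of arbitrarily large period~\cite{Ro83,PT93}. By Baire's theorem, the closure in (ii) therefore contains $\mathcal W_b$. It is disjoint from the relatively open set $\mathcal H_b$, whence (ii).

For (iii), note that having a wild set is an open condition. Let $\mu_n(a)$ be the proportion of those $b$ with $2^{-n-1}<|b|\le2^{-n}$ for which $H_{ab}$ has no wild set. By Proposition~\ref{p_local} and Fubini's theorem, $\int_{\mathcal A_k\cap U}\mu_n\le Cn^{-3}$ for large $n$. Hence $\mu_n\to0$ almost everywhere on $\mathcal S$.
\end{proof}

\section{Proof of Proposition~\ref{p_local}}\label{s_proof}
We first define an open condition on finitely many critical orbits, and show that most parameters satisfy it. Then we show that this condition forces a robust tangency.

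\subsection{Choice of the constants}
Fix $a_0\in\mathcal A_k$.

\begin{lemm}\label{l_1d}
Let $Q=Q_{a_0}$. There exist a finite union $Y\subset(-2,2)$ of compact intervals, a compact interval $J\subset Y$ with $0\in\inte J$, disjoint compact intervals $J_0,J_1\subset\inte J$ and an integer $s\ge1$ such that:
\begin{itemize}
\item $Q(Y)\subset\inte Y$;
\item $Q^s$ maps $J_0$ and $J_1$ diffeomorphically onto $J$, with $|DQ^s|\ge4$;
\item the iterated preimages of the fixed point $x_*$ of $Q^s|J_0$ are dense in $Y$.
\end{itemize}
\end{lemm}
\begin{proof}
Let $R$ be the smallest restrictive interval around $0$, possibly $I_{a_0}$, and let $q$ be its period. The map $Q^q|R$ is conjugate to a tent map with slope in $(\sqrt2,2]$ (see~\cite{MS93}). The slope is not $2$, since $0$ is recurrent. So every subinterval of $R$ has an iterate covering the core, and there is a compact interval $R'\subset\inte R$ containing the core with $Q^q(R')\subset\inte R'$. We obtain $Y$ by slightly enlarging $Q(R'),\dots,Q^{q-1}(R')$, one after the other, and adding $R'$. The preimages of any point of the core are dense in $Y$.

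The fixed point of $Q^q$ in the core is the limit of a backward orbit of $0$. This orbit does not contain $0$ again, so a small interval $J$ around $0$ pulls back diffeomorphically along it, and shrinks exponentially. Pull back further to a preimage of the fixed point in $\inte J$; the orbit of this preimage avoids $0$, which is recurrent. We get infinitely many disjoint, strongly expanding branches inside $J$. Compose two of them in both orders to obtain $J_0$ and $J_1$.
\end{proof}

We put
\[
m=4s+2,\qquad K=4m+8,\qquad L=3K+4 .
\]
The symbol $C_0$ stands for large constants depending only on the data chosen so far. Next we choose $\delta>0$, small with respect to these constants. In particular $[-4\delta,4\delta]\subset J$, $[a_0-2\delta,a_0+2\delta]\subset Y$, and for $a$ near $a_0$,
\begin{equation}\label{e_delta}
|Q_a^j(x)|\ge1/C_0\gg\delta\qquad\text{if }|x|\le4\delta\text{ and }1\le j\le3L .
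\end{equation}
By Ma\~n\'e's theorem~\cite{MS93} there is $T$ such that, for $a$ near $a_0$, we have $|DQ_a^T(x)|\ge3$ whenever $x\in Y$ and $|Q_a^j(x)|\ge\delta/2$ for all $j<T$.

The constants $C$ (large), $c$ (small) and those implicit in $O(\cdot)$ may also depend on $\delta$ and $T$. The interval $U\ni a_0$ is chosen after them, and $\beta$ is chosen last. We put
\[
\eta=|\log\beta|^{-20},\qquad N_0=\tfrac1{10}|\log\beta| .
\]

Unless stated otherwise, $g$ is $(a,\beta)$-H\'enon-like with $a\in\mathcal A_k\cap U$. It sends $\D=Y\times[-1,1]$ into its interior, and $\|Dg\|\le7$ on $B$. Given $z_0\in\D$ and a vector $w_0$, we write
\[
z_n=(x_n,y_n)=g^n(z_0),\qquad w_n=(\xi_n,\zeta_n)=D_{z_0}g^n(w_0).
\]
A nonzero vector $(\xi,\zeta)$ is \emph{horizontal} if $|\zeta|\le|\xi|$. If $w_n$ is horizontal and $|x_n|\ge\sqrt\beta$, then
\begin{equation}\label{e_step}
w_{n+1}\text{ is horizontal}\quad\text{and}\quad|\xi_{n+1}/\xi_n-2x_n|\le2\beta .
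\end{equation}
If $x_0=c_l+O(\beta)$ with $l\in\{1,L\}$, then $|x_n-c_{l+n}|\le C7^n\beta\le\sqrt\beta$ for $n\le N_0$. By Theorem~\ref{t_1d}(i), we then have
\begin{equation}\label{e_shadow}
|x_n|\ge\frac1{C_0(n+1)^2}\quad\text{and}\quad\prod_{i<n}|2x_i|\ge\frac{e^{n/k}}{C_0}\qquad\text{for }n\le N_0 .
\end{equation}

\begin{lemm}\label{l_free}
If $w_0$ is horizontal and $|x_i|\ge\delta$ for $i<n$, then $|w_n|\ge c\,2^{n/T}|w_0|$. If moreover $|x_n|<\delta$, then $|w_n|\ge\frac14\delta^{1/10}2^{n/T}|w_0|$.
\end{lemm}
\begin{proof}
Cut the orbit into blocks of length $T$ and a shorter last block. Each block is $O(\beta)$-close to a $Q_a$-orbit. By~\eqref{e_step}, each full block expands by at least $2$, and the last one by at least $c$. It remains to show that $|DQ_a^l(x)|\ge\delta^{1/10}$ when $x\in Y$, $|Q^i_a(x)|\ge\delta/2$ for $i<l$, and $|Q_a^l(x)|\le2\delta$.

Let $G\ni x$ be the maximal interval of monotonicity of $Q_a^l|I_a$. An endpoint of $Q_a^l(G)$ is either an endpoint of $I_a$, or a point $c_j$ with $1\le j\le l$ and $0\in\partial Q_a^{l-j}(G)$. In the second case $Q_a^j$ is monotone on an interval of length $\delta/2$. By Theorem~\ref{t_1d}, $j\le C_0|\log\delta|$, and so $|c_j|\ge\Delta:=|\log\delta|^{-2}/C_0$. Hence $Q_a^l(G)\supset(-\Delta,\Delta)$. Since $2\delta\le\Delta/2$, the Koebe principle~\cite{MS93} gives $|DQ_a^l(x)|\ge\Delta/C_0\ge\delta^{1/10}$.
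\end{proof}

\subsection{Passing through the fold}
A \emph{flat curve} is a graph $y=\gamma(x)$ over an interval, with $|\gamma'|,|\gamma''|\le1$. Its \emph{length} is the length of this interval. The next lemma says that a folded curve is flat again after $L$ iterations, unless it comes extremely close to the tip of the fold. It also says that, up to an error $\beta^L$, the number of tips is bounded. It holds for all $a\in U$.

\begin{lemm}\label{l_fold}
Let $\gamma\subset\D$ be a flat curve.
\begin{enumerate}[(i)]
\item If $|x|\ge\delta/2$ on $\gamma$, then $g(\gamma)$ is flat.
\item If $|x|\le3\delta$ on $\gamma$, then the abscissa $\Phi(x)$ of $g^L(x,\gamma(x))$ is $C_0\beta$-close to $Q_a^L$ in the $C^2$-norm, and $1/C_0\le|\Phi''|\le C_0$. If moreover $|\Phi'|\ge\beta^{K+1}$, then $g^L(\gamma)$ is flat.
\item There are points $V_\omega\in\D$, indexed by the real zeros $\omega$ of $Q^L_{a_0}$, with the following property. If $w_0$ is horizontal and $|x_L|\le2\delta$, then for some $\omega$,
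\[
|z_{2L}-V_\omega|\le C_0\big(|\xi_{2L}/\xi_L|^2+\beta^L\big).
\]
The points $V_\omega$ depend continuously on $g$ and are $C_0\beta$-close to $(c_L,0)$. In a $\beta$-H\'enon-like family, $a\mapsto V_\omega(f_a)$ is $C_0\beta$-close to $a\mapsto(c_L(a),0)$ in the $C^1$-norm.
\end{enumerate}
\end{lemm}

A time $i$ is a \emph{visit} of the orbit if $|x_i|<\delta$. By~\eqref{e_delta}, two times at which $|x_i|\le3\delta$ are more than $3L$ apart. An orbit $(z_n,w_n)_{n\ge0}$ is \emph{admissible} if $w_0$ is horizontal and there is no visit before time $L$. Its \emph{step times} are all the times except those in the intervals $(i,i+L)$, where $i$ is a visit. The \emph{depth} of a visit $i$ is
\[
d_i=|\xi_{i+L}/\xi_i| ,
\]
and we put $d_i=1$ at the other step times. The orbit is \emph{$\ve$-safe before $n$} if $d_i\ge\ve$ for all visits $i<n$, and \emph{$\ve$-safe} if this holds for all visits. When $\ve=\beta^{K+1}$ we just say \emph{safe}.

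By Lemma~\ref{l_fold}, if an admissible orbit is safe before $n$, then $w_i$ is horizontal at all step times $i\le n$, and every visit $i\le n$ satisfies
\begin{equation}\label{e_depth}
|x_i|/C_0-C_0\beta\le d_i\le C_0(|x_i|+\beta).
\end{equation}

\subsection{Expansion along safe orbits}
Let $\psi_j$ be the abscissa of $g^j(V_\omega)$ and let $P_j=\prod_{i<j}|2\psi_i|$; we omit $\omega$ from the notation. Consider the open condition
\begin{equation}\tag{$\mathcal C_{N,M}$}
|\psi_j|>\eta\quad\text{and}\quad P_j>e^{j/M}/M\qquad\text{for all $\omega$ and all }0\le j\le N .
\end{equation}
We will use it for two values of $M$, both independent of $\beta$. The constants $c$, $C$, $\lambda$ below depend on $M$ but not on $N$. The choice of $\delta$ depends on neither.

\begin{lemm}[Binding]\label{l_bind}
Assume $(\mathcal C_{N,M})$, and let $\beta^{K+1}\le d\le C_0\delta$ with $Md^{-3/2}\le e^{N/M}$. Suppose that $|z_0-V_\omega|\le C_0d^2$ and that $w_0$ is horizontal. Let $p$ be the least integer with $P_p\ge d^{-3/2}$. Then $p\le C|\log d|$, and for $0\le j\le p$ the vector $w_j$ is horizontal and
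\[
|x_j|\ge\tfrac12\max(d^{1/4},\eta),\qquad|w_j|\ge\tfrac12P_j|w_0| .
\]
\end{lemm}
\begin{proof}
By $(\mathcal C_{N,M})$ we have $p\le N$ and $p\le C|\log d|$. We claim that $p\le d^{-1/8}$ and that $|\psi_j|\ge\max(d^{1/4},\eta)$ for $j\le p$. If $d<\eta^4$, this holds because $\beta$ is small. If $d\ge\eta^4$, then~\eqref{e_shadow} gives $p\le C_0|\log d|\le N_0$ and $|\psi_j|\ge|\log d|^{-2}/C_0$, so it holds because $\delta$ is small.

The distances $\Delta_j=|z_j-g^j(V_\omega)|$ satisfy $\Delta_{j+1}\le(|2\psi_j|+\Delta_j+2\beta)\Delta_j$. As long as $\Delta_j\le2P_j\Delta_0$ and $j\le p$, we have $\Delta_j\le C_0d^{1/2}$, and the sum of the relative errors $(\Delta_j+2\beta)/|\psi_j|$ is at most
\[
(p+1)(C_0d^{1/4}+2\beta/\eta)\le1/10 .
\]
By induction $\Delta_j\le2P_j\Delta_0$ for all $j\le p$. The conclusion now follows from~\eqref{e_step}.
\end{proof}

\begin{lemm}[Expansion]\label{l_exp}
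There are $c>0$ and $\lambda>1$ with the following property. Assume $(\mathcal C_{N,M})$, and let $\ve\ge\beta^{K+1}$ with $M\ve^{-3/2}\le e^{N/M}$. Let $i<n$ be step times of an admissible orbit which is safe before $n$, and whose visits in $[i,n)$ have depth at least $\ve\le 1$. Then:
\begin{enumerate}[(i)]
\item $|w_n|\ge c\,\ve\,\lambda^{n-i}|w_i|$;
\item if $n$ is a visit and $|x_n|<\frac12\max(\ve^{1/4},\eta)$, then $|w_n|\ge c\,d_i^{-1/4}\lambda^{n-i}|w_i|$.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $i'\in[i,n)$ be a visit, of depth $d$. Since $i'-L$ is a step time, Lemma~\ref{l_fold}(iii) gives $|z_{i'+L}-V_\omega|\le C_0d^2$. So Lemma~\ref{l_bind} applies from time $i'+L$ on. We call $[i',i'+L+p]$ the \emph{bound period} of $i'$. It expands the vector by at least $\frac12d^{-1/2}$.

A \emph{block} is a bound period followed by the $l\ge0$ iterations leading to the next visit. By Lemma~\ref{l_free}, a block expands by at least
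\[
\tfrac18\,d^{-1/2}\delta^{1/10}2^{l/T}\ge d^{-3/8}2^{l/T}\ge d^{-1/4}\lambda^{L+p+l}.
\]
The first inequality holds because $d\le C_0\delta$ and $\delta$ is small. The second holds for $\lambda$ close to $1$, because $L+p\le C|\log d|$.

Split $[i,n]$ into an initial stretch without visits, consecutive blocks, and possibly an incomplete last block. Apart from the factor $\lambda$ per iteration, the initial stretch contributes at least $c$. The incomplete block contributes at least $c\ve$, by Lemmas~\ref{l_free} and~\ref{l_bind} and the bound $P_j>e^{j/M}/M$. This proves (i).

In case (ii), Lemma~\ref{l_bind} shows that $n$ is not in the bound period of any visit in $[i,n)$. So there is no incomplete block. If $i$ is a visit, the first block provides the factor $d_i^{-1/4}$.
\end{proof}

\subsection{Exclusion of parameters}
By~\eqref{e_shadow}, condition $(\mathcal C_{\lfloor N_0\rfloor,M_0})$ always holds, for a constant $M_0$. This is enough to apply Lemma~\ref{l_exp} with $\ve=\eta^2$.

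Suppose that $|\psi_i|>\eta$ for all $i<j$, where $j\le|\log\beta|^2$. The orbit of $(V_\omega,\be_1)$ is admissible, and it is $\eta^2$-safe before $j$ by~\eqref{e_depth}. By~\eqref{e_step}, $|w_n|/P_n\in[\frac12,2]$ for $n\le j$. Lemma~\ref{l_exp}(i) gives $P_n\ge c\eta^3\lambda^n$ for all $n\le j$, where the extra factor $\eta$ takes care of the times which are not step times. For $n\ge N_0$ this exceeds $\lambda^{n/2}$, and for $n\le N_0$ we have~\eqref{e_shadow}. Hence there is a constant $M$ such that
\begin{equation}\label{e_CE}
P_n>e^{n/M}/M\qquad\text{for all }n\le j .
\end{equation}

We fix this $M$ and put $N=\lceil2M(K+1)|\log\beta|\rceil$. We say that $g$ is \emph{good} if it satisfies $(\mathcal C_{N,M})$. By~\eqref{e_CE}, this amounts to $|\psi_j|>\eta$ for all $\omega$ and all $j\le N$. For good maps, Lemmas~\ref{l_bind} and~\ref{l_exp} apply down to the depth $\beta^{K+1}$.

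\begin{prop}\label{p_good}
The set of $a\in\mathcal A_k\cap U$ for which $f_a$ is not good has measure at most $C|\log\beta|^{-3}$.
\end{prop}
\begin{proof}
We use a covering argument similar to that of Tsujii~\cite{Ts93}. We may assume that Lemma~\ref{l_fold} holds on a neighborhood of the closure of $U$. Fix $\omega$ and $j\le N$. Let $\mathcal E$ be the set of $a\in\mathcal A_k\cap U$ for which $j$ is the first time with $|\psi_j(a)|\le\eta$, and let $a\in\mathcal E$. Then $j>N_0$.

Apply Lemma~\ref{l_exp}(ii) with $\ve=\eta^2$ and $n=j$. At a step time $i<j$ we have $d_i\le C|\psi_i|$, hence $P_i/|\psi_i|\le C\eta^{-3/4}\lambda^{i-j}P_j$. At any other time, $P_i/|\psi_i|\le CP_{i'}$, where $i'$ is the next step time. Therefore
\begin{equation}\label{e_sum}
\sum_{i<j}P_i(a)/|\psi_i(a)|\le C\eta^{-3/4}P_j(a).
\end{equation}

Let $I$ be the interval with center $a$ and radius $r=\eta^{4/5}/P_j(a)$. The vectors $u_i=\frac{d}{da}f_a^i(V_\omega(f_a))$ satisfy $u_{i+1}=Df_a(u_i)+\be_1+O(\beta)$. We claim that on $I$, for all $i\le j$,
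\[
\tfrac12\le P_i/P_i(a)\le2,\qquad|\psi_l|\ge\eta/2\ \text{ for }l<i,\qquad|u_i|\le CP_i(a).
\]
Indeed, if the first two bounds hold up to time $i$, then the third follows from $|u_{l+1}|\le(|2\psi_l|+2\beta)|u_l|+2$ and~\eqref{e_CE}. If moreover $i<j$, then by~\eqref{e_sum} we have on $I$
\[
\sum_{l\le i}|\psi_l/\psi_l(a)-1|\le Cr\sum_{l<j}P_l(a)/|\psi_l(a)|\le C\eta^{1/20},
\]
which gives the first two bounds at time $i+1$.

Put $\tilde P_i=\prod_{l<i}2\psi_l$. The recursion for $u_i$ now yields, on $I$,
\[
\psi_j'/\tilde P_j=\psi_0'+\sum_{i=1}^j1/\tilde P_i+O(N\beta/\eta).
\]
The terms of the sum are bounded by $2Me^{-i/M}$. So, as $\beta\to0$, the right-hand side differs by a uniformly small amount from
\[
c_L'(a)+\sum_{i\ge1}1/DQ_a^i(c_L)=DQ_a^{L-1}(a)\,\mathcal T(a).
\]
By Theorem~\ref{t_1d}, $|\psi_j'|\ge cP_j(a)$ on $I$. Since $|\psi_j|\le\eta$ on $\mathcal E$, we get
\[
\Leb(\mathcal E\cap I)\le C\eta/P_j(a)\le C\eta^{1/5}|I| .
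\]
We can cover $\mathcal E$ by such intervals with multiplicity at most two. Thus $\Leb\mathcal E\le C\eta^{1/5}=C|\log\beta|^{-4}$, and it remains to sum over $\omega$ and $j\le N$.
\end{proof}

\subsection{A tangency for every good map}
Let $g$ be good. The \emph{orbit of $t$} means the admissible orbit with $z_0=(t,0)$ and $w_0=\be_1$, where $t=a+O(\beta)$. If this orbit is $\frac12\beta^K$-safe, then
\begin{equation}\label{e_kappa}
|w_n|\ge3\kappa^n\qquad\text{for all }n\ge1,
\end{equation}
where $\kappa\in(0,1)$ is independent of $\beta$. For $n\le N_0$ this follows from~\eqref{e_shadow}. For $n>N_0$, Lemma~\ref{l_exp}(i) and $\|Dg\|\le7$ give $|w_n|\ge c\beta^K\ge ce^{-10Kn}$.

The following is a version of the construction of long stable curves in~\cite{BC91}.

\begin{lemm}\label{l_fol}
There is a function $\sigma$ on $[a-\delta,a+\delta]\times[-1,1]$, with $\|\sigma\|_{C^1}\le C\beta$, which has the following property. If $|t-a|\le\delta/2$ and $|D_{(t,0)}g^n(\be_1)|\ge2\kappa^n$ for all $n\ge1$, then along the integral curve of the vector field $(\sigma,1)$ through $(t,0)$,
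\[
|Dg^n(\sigma,1)|\le(C\beta)^n\qquad\text{for all }n\ge1.
\]
In a $\beta$-H\'enon-like family, the bound on $\|\sigma\|_{C^1}$ includes the derivative with respect to the parameter.
\end{lemm}

We call this integral curve the \emph{leaf of $t$}. Let $\pi$ be the function equal to $t$ on the leaf of $t$. It is of class $C^1$, with $\partial_x\pi=1+O(\beta)$ and $\partial_y\pi=-\sigma\,\partial_x\pi$.

The two branches of Lemma~\ref{l_1d} continue to a horseshoe of $g^s$, whose orbit under $g$ we denote by $\Gamma$. Let $\Omega\in\Gamma$ be the continuation of $x_*$. The local unstable manifolds of the horseshoe are flat curves $\gamma_\bi$ over $J$, indexed by the past itineraries $\bi\in\{0,1\}^{\mathbb N}$.

\begin{lemm}\label{l_thin}
For every $\bi$ there are numbers $\Pi_n$, with $\Pi_0=1$ and $c\beta^{2s}\le\Pi_{n+1}/\Pi_n\le1/2$, such that on $J$
\[
c\beta^{2s}\Pi_n\le|\gamma_\bi-\gamma_\bj|\le C\Pi_n
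\]
whenever the longest common initial word of $\bi$ and $\bj$ has length $n$.
\end{lemm}

Consider the function $x\mapsto\pi\circ g(x,\gamma_\bi(x))=x^2+a+O(\beta)$ on $[-\delta,\delta]$. Its derivative is the product of $\partial_x\pi$ and a function which is $O(\beta)$-close to $2x$ in the $C^1$-norm. So it has a unique critical point, which is a minimum. Denote the minimum value by $\tau(\bi)$. The curve $g(\gamma_\bi)$ is tangent to the leaf of $\tau(\bi)$, and the tangency is quadratic. Put
\[
E=\{\tau(\bi):\bi\in\{0,1\}^{\mathbb N}\}\subset[a-C\beta,a+C\beta].
\]
This compact set satisfies:
\begin{equation}\label{e_perfect}
\forall t\in E,\ \forall r\in(0,1],\ \exists t'\in E:\qquad\beta^mr\le|t-t'|\le r .
\end{equation}
Indeed, $\partial_y(\pi\circ g)=\partial_x\pi\cdot(\partial_yh_1-\sigma\partial_yh_2)$ has constant sign and modulus in $[\beta/2A,2\beta]$. Given $t=\tau(\bi)$, let $n$ be the least integer with $\Pi_n\le r$, and take $\bj$ as in Lemma~\ref{l_thin}. Then $c\beta^{4s+1}r\le|\tau(\bi)-\tau(\bj)|\le C\beta r$.

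\begin{prop}\label{p_game}
If $g$ is good, there is $t=t(g)\in E$ whose orbit is $\frac12\beta^K$-safe and which satisfies $t\ge\min E+\frac12\beta^m$.
\end{prop}
\begin{proof}
We first explain how to repair one bad visit. Suppose that the orbit of $t\in E$ is $\frac12\beta^K$-safe before a visit $n$ with $d_n<\beta^K$. By~\eqref{e_depth}, $|x_n|=O(\beta)$, so Lemma~\ref{l_exp}(ii) applies. Put $\rho=\beta^{K-m-1}$. Let $I$ be the interval with center $t$ and radius $\rho/|w_n|\le C\rho\lambda^{-n}$. For every step time $i<n$,
\[
\epsilon_i:=\frac{\rho\,|w_i|}{d_i\,|w_n|}\le C\rho\,d_i^{-3/4}\lambda^{i-n}\le C\beta^{K/4-m-1}\lambda^{i-n}=C\beta\lambda^{i-n}.
\]

We show by induction on the step times $i\le n$ of $t$ that $g^i(I\times\{0\})$ is flat and that $\xi_i/\xi_i(t)\in[\frac12,2]$ on $I$. If this holds at a time $i<n$, the curve has length at most $4\epsilon_id_i$. The next step, $g$ or $g^L$, acts on its abscissa by a map whose second derivative is at most $C_0$ and whose first derivative at $z_i$ has modulus at least $\delta d_i$. So along the curve this derivative varies by a factor $1+O(\epsilon_i)$, and Lemma~\ref{l_fold} shows that the next curve is flat. As $\sum\epsilon_i=O(\beta)$, the induction goes through.

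By~\eqref{e_perfect} there is $t'\in E\cap I$ with $|t'-t|\ge\beta^m\rho/|w_n|$. At time $n$, the abscissas of the orbits of $t$ and $t'$ differ by at least $\frac12\beta^{K-1}$ and at most $2\rho$. Since $|\Phi''|\ge1/C_0$,
\[
d_n(t')\ge\beta^{K-1}/(2C_0)-\beta^K\ge\beta^K .
\]
An earlier visit $i$ of $t'$ is of one of two kinds. Either it is a visit of $t$, and then $d_i(t')\ge(1-C\beta\lambda^{i-n})d_i(t)$. Or it takes place in $\{|x|\ge\delta/2\}$, and then $d_i(t')\ge c$.

Now start from $t_0=\max E$ and put $n_{-1}=0$. Given $t_l$, let $n_l$ be its first visit after $n_{l-1}$ of depth less than $\beta^K$. If there is none, stop. Otherwise repair it, and call the new point $t_{l+1}$. By induction, every visit $i\le n_l$ of $t_{l+1}$ has depth at least
\[
\beta^K\prod_{n>i}(1-C\beta\lambda^{i-n})\ge\tfrac12\beta^K ,
\]
so the procedure can be continued. As $|t_{l+1}-t_l|\le C\rho\lambda^{-n_l}$, the sequence stops at, or converges to, a point $t\in E$ with $|t-t_0|\le C\rho\le\frac12\beta^m$. In the second case, each visit of $t$ is a visit of $t_l$ for all large $l$. So in both cases the orbit of $t$ is $\frac12\beta^K$-safe. Finally, $t_0\ge\min E+\beta^m$ by~\eqref{e_perfect}.
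\end{proof}

By~\eqref{e_kappa} and Lemma~\ref{l_fol}, the leaf of $t(g)$ is exponentially contracted. It has a quadratic tangency with an unstable manifold of $\Gamma$.

\subsection{The wild hyperbolic set}
We now show that this leaf lies in a stable manifold of a hyperbolic set homoclinically related to $\Gamma$. First we check that small curves grow to a size independent of $\beta$.

\begin{lemm}\label{l_grow}
Let $g$ be good. Let $\gamma\subset\D$ be a compact flat curve whose points, with their tangent vectors, have admissible orbits. Suppose that one of these orbits is $\frac14\beta^K$-safe. Then $\gamma$ crosses transversally the stable manifold of the orbit of $\Omega$.
\end{lemm}
\begin{proof}
We claim that some iterate of a subarc of $\gamma$ is a flat curve of length at least $\ell_1$, where $\ell_1\le\delta/4$ is a constant to be chosen. Suppose not. Then, by Lemma~\ref{l_fold} and induction, if all orbits from a subarc are safe before $n$, its image is flat at every step time $i\le n$ of any one of these orbits. By Lemma~\ref{l_exp}(i), the orbits from a nontrivial subarc cannot all be safe forever.

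For $\ell\ge\beta^{K+1}$, consider the following property $\mathcal P(\ell)$: there are a subarc $\gamma'$ and a time $n$ such that all orbits from $\gamma'$ are safe before $n$ and have a visit at $n$, and the depths of these visits fill exactly $[\ell,2\ell]$. By Lemma~\ref{l_fold}(ii), $g^n(\gamma')$ then has length at least $\ell/C_0$.

Property $\mathcal P(\beta^{K+1})$ holds. Indeed, consider the first time at which an orbit from $\gamma$ has a visit of depth less than $\beta^{K+1}$. The whole image of $\gamma$ then lies in $\{|x|<\delta\}$, and the distinguished orbit has depth at least $\frac14\beta^K$.

Assume $\mathcal P(\ell)$ with $\ell\le\ell_2$, where $\ell_2$ is a small constant independent of $\ell_1$. Let $n'>n$ be the first time at which an orbit from $\gamma'$ has a visit of depth less than $\ell$. The curve $g^{n'}(\gamma')$ is flat and contains a point with $|x|\le C_0(\ell+\beta)$, so it lies in $\{|x|<\delta\}$. If it lies in $\{|x|<\frac12\max(\ell^{1/4},\eta)\}$, then its length is at least $c\ell^{3/4}$, by Lemma~\ref{l_exp}(ii) applied between $n$ and $n'$. Otherwise its length is at least $\frac14\ell^{1/4}$. In both cases $\Phi'$ varies along it by at least $c\ell^{3/4}>10\ell$, and $\mathcal P(2\ell)$ follows.

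Thus $\mathcal P(\ell)$ holds for some $\ell>\ell_2$. This is absurd if $\ell_1<\ell_2/C_0$, and the claim is proved.

By Lemma~\ref{l_1d}, there is a finite set of iterated preimages of $x_*$ which meets the middle third of every interval of length $\ell_1$ in $Y$. Their orbits avoid $0$. So for $U$ and $\beta$ small, the vertical segments of $\D$ through these points continue to almost vertical curves in the stable manifold of the orbit of $\Omega$. One of them crosses our flat curve transversally.
\end{proof}

\begin{prop}\label{p_wild}
Every good map $f$ has a transitive hyperbolic set $\tilde\Lambda\supset\Gamma$ such that, for all $g$ which are $C^2$-close to $f$, the leaf of $t(g)$ lies in a stable manifold of $\tilde\Lambda(g)$. In particular $\tilde\Lambda$ is wild.
\end{prop}
\begin{proof}
All maps near $f$ are good. Let $\Lambda$ be the set of limits of sequences $g_l^{n_l}(t(g_l),0)$ with $g_l\to f$ and $n_l\to\infty$. It is compact and $f$-invariant. By Lemma~\ref{l_exp}(i), each of its points carries a vector $w\neq0$ with $|Df^j(w)|\ge c'\lambda^{j-i}|Df^i(w)|$ for all integers $i\le j$, where $c'>0$ depends on $f$. Since $|\det Df|<1$, the direction of $w$ is unique, hence continuous and invariant, and the quotient by it is uniformly contracted. So $\Lambda$ is hyperbolic.

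Let $r>0$ be small. Take a finite $r$-dense subset of $\Lambda$, and draw an arrow $z\to z'$ whenever $|f(z)-z'|\le20r$. By the Shadowing Lemma, the irreducible components of this graph define transitive hyperbolic sets $\Lambda_1,\dots,\Lambda_q$ near $\Lambda$, together with their continuations. In each of them the periodic orbits are dense and homoclinically related. By the definition of $\Lambda$ there is $n_0$ such that, for $g$ near $f$, the orbit of $t(g)$ stays $r$-close to $\Lambda$ from time $n_0$ on. It therefore follows an infinite path of the graph, and this path ends in one component. Hence the leaf of $t(g)$ lies in a stable manifold of some $\Lambda_l(g)$.

Shrinking the neighborhood of $f$, we keep only the indices $l$ which occur for maps $g$ arbitrarily close to $f$. Let us show that each such $\Lambda_l$ is homoclinically related to $\Gamma$ for the map $f$.

\emph{From $\Lambda_l$ to $\Gamma$.} Passing to the limit, we see that the unstable vectors along an orbit of $\Lambda$ have two properties. The vector $w_n$ is horizontal if $|x_i|>\delta$ for $n-L<i<n$, and $|\xi_{n+L}/\xi_n|\ge\frac12\beta^K$ if $|x_n|\le2\delta$. For $r$ small, orbit segments of length $4L$ in $\Lambda_l$, with their unstable directions, are close to those in $\Lambda$. Choose on a periodic orbit of $\Lambda_l$ a point $z_0$ with $|x_i|\ge2\delta$ for $|i|\le L$. With its unstable direction, it has an admissible and $\frac14\beta^K$-safe orbit. By Lemma~\ref{l_fold} and the convergence of the graph transform, a small arc of its unstable manifold is flat. Lemma~\ref{l_grow} applies to this arc.

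\emph{From $\Gamma$ to $\Lambda_l$.} Let $g$ be close to $f$ and have index $l$, and let $\tau(\bj)=\min E$. Since $t(g)\ge\tau(\bj)+\frac12\beta^m$, the curve $g(\gamma_\bj)$ crosses the leaf of $t(g)$ at an angle bounded below independently of $g$. By the Inclination Lemma there is $n_1\ge n_0$, independent of $g$, such that $g^{n_1+1}(\gamma_\bj)$ contains a curve tangent to the unstable cones, of a size independent of $r$, and centered $r$-close to $g^{n_1}(t(g),0)$. If $g$ is close enough to $f$, the corresponding unstable curve of $f$ has the same properties, with $2r$ in place of $r$. The points whose $f$-orbits shadow the path of $t(g)$ from time $n_1$ on form a local stable curve, contained in a stable manifold of $\Lambda_l$. The two curves cross transversally.

The union of $\Gamma$, the sets $\Lambda_l$ which we kept, and transverse connecting orbits is hyperbolic and chain transitive. The above graph construction, applied to this union, encloses it in a transitive hyperbolic set $\tilde\Lambda$.
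\end{proof}

\subsection{Speed of the unfolding}
Let $a\in\mathcal A_k\cap U$ be such that $f_a$ is good. For $a'$ close to $a$, the map $g=f_{a'}$ is $(a,\beta)$-H\'enon-like and good, and Proposition~\ref{p_wild} applies.

\begin{lemm}\label{l_speed}
The tangency between $g(\gamma_\bi)$ and the leaf of $t=t(g)=\tau(\bi)$ is unfolded with nonzero speed by the family.
\end{lemm}
\begin{proof}
Let the parameter vary near $a'$. We keep $\bi$ fixed, and we let $(t,0)$ move so that it stays on the continuation of its stable manifold. By~\eqref{e_kappa} and hyperbolicity, the hypothesis of Lemma~\ref{l_fol} persists, so this stable manifold still contains the leaf of $t$. Writing a dot for the derivative at $a'$, we must prove that $\dot\tau(\bi)\neq\dot t$.

The graphs $\gamma_\bi$ move with bounded speed. Moreover $\partial_a\pi$ and $\partial_y(\pi\circ g)$ are $O(\beta)$, and $\partial_af=\be_1+O(\beta)$. Differentiating the minimum which defines $\tau(\bi)$, we get $\dot\tau(\bi)=1+O(\beta)$.

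Next we estimate the growth along the orbit $(z_n,w_n)$ of $t$. Let $z\in\gamma_\bi$ be the preimage of the point of tangency. By Lemma~\ref{l_fol}, the tangent vector at $z$ is contracted by a factor $O(\beta^{L-1})$ under $Dg^L$, and $|g^L(z)-z_{L-1}|=O(\beta^{L-1})$. The preimages of this vector are horizontal. So Lemma~\ref{l_fold}(iii) gives $|z_{L-1}-V_\omega|\le\beta^{2K}$ for some $\omega$. By Lemma~\ref{l_bind} with $d=\beta^K$, we have $|w_n|\ge ce^{n/M}$ up to a step time $i$ at which $|w_i|\ge c\beta^{-3K/2}$. At the later step times, $|w_n|\ge c\beta^{-K/2}\lambda^{n-i}$ by Lemma~\ref{l_exp}(i). Hence for every $l$,
\begin{equation}\label{e_tail}
\sum_{n\ge l,\ n\text{ a step time}}1/|w_n|\le Ce^{-l/M}+C\beta^{K/2}.
\end{equation}

Let $\theta_n$ be the linear form at $z_n$ which vanishes on the stable direction and satisfies $\theta_n(w_n)=1$. Then $\theta_n=\theta_{n+1}\circ Dg$, and $\|\theta_n\|$ decays exponentially by hyperbolicity. We always have $\|\theta_n\|\le7\|\theta_{n+1}\|$. When $w_n$ is horizontal,
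\begin{equation}\label{e_theta}
|\theta_n(\be_2)|\le\beta\|\theta_{n+1}\|,\qquad|\theta_n(\be_1)-1/\xi_n|\le\beta\|\theta_{n+1}\| .
\end{equation}
Summing these inequalities, we find that $\sum_{n\ge l}\|\theta_n\|$ also satisfies a bound of the form~\eqref{e_tail}.

The velocities $\dot z_n$ are bounded in $n$, because $z_0$ follows the continuation of a stable manifold. They satisfy $\dot z_{n+1}=Dg(\dot z_n)+\partial_af(z_n)$. Applying $\theta_{n+1}$ and summing over $n$, we obtain
\[
-\dot t=\sum_{n\ge1}\theta_n\big(\partial_af(z_{n-1})\big).
\]
By~\eqref{e_theta}, for each fixed $n$ the $n$-th term differs from $1/DQ_a^n(a)$ by an amount which tends to zero uniformly with $\beta$. By~\eqref{e_tail}, the tails are uniformly small. So for $\beta$ small, $|\dot\tau(\bi)-\dot t-\mathcal T(a)|<1/(2k)$, whereas $|\mathcal T(a)|\ge1/k$.
\end{proof}

Every local stable or unstable manifold of $\tilde\Lambda$ is a $C^2$-limit of arcs of the corresponding manifold of the orbit of $\Omega$, and their velocities with respect to the parameter converge as well (see~\cite{PT93}). By Lemma~\ref{l_speed}, every $a'$ near $a$ is therefore a limit of parameters at which a quadratic homoclinic tangency of this orbit is unfolded with nonzero speed. Together with Proposition~\ref{p_wild}, this shows that $a\in\mathcal W$ whenever $f_a$ is good. Proposition~\ref{p_local} now follows from Proposition~\ref{p_good}.\qed

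\section{Conclusions}
The set $\mathcal S$ is nowhere dense, and yet an arbitrarily small Jacobian turns almost all of it into an open set of robustly non-hyperbolic maps. Together with the hyperbolic windows, this open set asymptotically exhausts the parameter line.

Our result is asymptotic in $b$. We do not prove that $\mathcal H_b\cup\mathcal W_b$ has full measure, or that it is dense, for any fixed $b\ne0$. Among the parameters which we discard are those where a critical orbit comes very close to the critical line before time $N$. Some of them are renormalizable, and it seems natural to study them by repeating the argument for the renormalized family.

Finally, Corollary~\ref{c_henon}(ii) determines the asymptotic measure of the closure of the set of parameters with infinitely many sinks. It says nothing about the measure of this set itself.

\appendix
\section{Proofs of the geometric lemmas}\label{s_app}
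\subsection{Proof of Lemma~\ref{l_fold}}
Let $w_j$ be the derivative of $x\mapsto g^j(x,\gamma(x))$, and put $q_j=\det(w_j,w_j')$. Where $w_j$ is horizontal, $g^j(\gamma)$ is a graph with second derivative $q_j/\xi_j^3$. The second component of $g$ has $C^2$-norm less than $\beta$. Hence $|\det Dg|\le C_0\beta$ and
\begin{equation}\label{e_curv}
|q_{j+1}|\le C_0\beta\big(|q_j|+|w_j|^3\big),\qquad|q_0|\le1 .
\end{equation}
Item (i) follows from~\eqref{e_step} and~\eqref{e_curv}.

In (ii), the closeness of $\Phi$ to $Q_a^L$ is clear, and $D^2Q_a^L(0)=2DQ_a^{L-1}(a)\neq0$. If $w_{j+1}$ is not horizontal, then $|w_{j+1}|\le2\beta|w_j|$. If $w_j$ is horizontal for some $1\le j\le L$, then by~\eqref{e_delta} and~\eqref{e_step} the vectors $w_j,\dots,w_L$ are horizontal and $|w_j|\le C_0|\Phi'|$. Consequently
\begin{equation}\label{e_w}
|w_j|\le C_0\big(|\Phi'|+\beta^j\big)\qquad\text{for }0\le j\le L,
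\end{equation}
and $w_L$ is horizontal as soon as $|\Phi'|>(2\beta)^L$. By~\eqref{e_curv} and~\eqref{e_w},
\[
|q_L|\le C_0\sum_{j<L}\beta^{L-j}|w_j|^3\le C_0\big(\beta|\Phi'|^3+\beta^L\big).
\]
If $|\Phi'|\ge\beta^{K+1}$, then $|q_L|/|\Phi'|^3\le C_0\beta$, because $L=3K+4$. So $g^L(\gamma)$ is flat.

For (iii), note that by~\eqref{e_delta} the map $Q_a^L$ has no critical value in $[-4\delta,4\delta]$. The preimage of this interval is thus a union of short intervals $I_\omega$, one for each $\omega$. Each is mapped diffeomorphically, and $|Q_a^j|\ge1/C_0$ on $I_\omega$ for $j<L$. So the image under $g^L$ of a flat curve over $I_\omega$ contains a flat curve over $[-3\delta,3\delta]$.

Each of these $L$ graph transforms contracts the $C^1$-distance between flat curves by a factor $C_0\beta$. Indeed, suppose two curves are at distance $\Delta$. Two of their points whose images have the same abscissa have abscissas within $C_0\beta\Delta$ of each other. The ordinate and the slope of the image are $C_0\beta$-Lipschitz functions of the point and the slope. Hence any two of the resulting curves over $[-3\delta,3\delta]$ are $C_0\beta^L$-close in the $C^1$-norm.

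Let $\gamma^\omega$ be the curve obtained from $I_\omega\times\{0\}$. Its function $\Phi$ has a unique critical point $x^\omega$, with $|x^\omega|\le C_0\beta$. We set $V_\omega=g^L(x^\omega,\gamma^\omega(x^\omega))$.

Given $(z_0,w_0)$ as in (iii), we have $x_0\in I_\omega$ for some $\omega$. Put $d=|\xi_{2L}/\xi_L|$, and compare $I_\omega\times\{0\}$ with the segment through $z_0$ directed by $w_0$. We get
\[
|z_{2L}-g^L(x_L,\gamma^\omega(x_L))|\le C_0\beta^L,\qquad|\Phi'(x_L)|\le d+C_0\beta^L .
\]
Hence $|x_L-x^\omega|\le C_0(d+\beta^L)$. Integrating~\eqref{e_w} with $j=L$ between $x^\omega$ and $x_L$ gives the required inequality.

Finally, in a family we have $V_\omega=f_a^{2L}(u(a),0)$, where $u(a)\in I_\omega$ is the nondegenerate critical point of the abscissa of $f_a^{2L}(\cdot,0)$. The map $(a,u)\mapsto f_a^{2L}(u,0)$ is $C_0\beta$-close to $(Q_a^{2L}(u),0)$ in the $C^2$-norm. The last assertion follows from the Implicit Function Theorem.\qed

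\subsection{Proof of Lemma~\ref{l_fol}}
In this proof $\|\cdot\|$ is the Euclidean norm and $w_n=Dg^n(\be_1)$. Put
\[
\sigma_n=-\langle w_n,Dg^n(\be_2)\rangle/\|w_n\|^2,
\]
so that $\sigma_0=0$ and $Dg^n(\sigma_n,1)=\det Dg^n\cdot w_n^\perp/\|w_n\|^2$. It follows that
\[
\sigma_{n+1}-\sigma_n=-\det Dg^n\cdot\frac{\langle w_{n+1},Dg(w_n^\perp)\rangle}{\|w_n\|^2\,\|w_{n+1}\|^2}.
\]
Let $\chi$ be a smooth function equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Put $\chi_n=\chi(\|w_n\|/\kappa^n)$ and
\[
\sigma=\sum_{n\ge0}\chi_n\chi_{n+1}(\sigma_{n+1}-\sigma_n).
\]
The $C^1$-norms of $w_n$, $\det Dg^n$ and $Dg(\be_2)$ are at most $C^n$, $(C\beta)^n$ and $C\beta$ respectively, also with respect to the parameter. So the $n$-th term has $C^1$-norm at most $(C\beta)^{\max(n,1)}$, and $\|\sigma\|_{C^1}\le C\beta$.

Let $t$ be as in the statement. We show by induction on $n$ that $\|w_j\|\ge\kappa^j$ on the whole leaf of $t$ for all $j\le n$. This is clear for $n=0$. If it holds for $n$, then on the leaf $|\sigma-\sigma_j|\le(C\beta)^j$ for $1\le j\le n$, and so
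\begin{equation}\label{e_contr}
|Dg^j(\sigma,1)|\le(C\beta)^j\qquad\text{for }1\le j\le n .
\end{equation}
Thus, for $0\le j\le n$, the differential $Dg$ varies by at most $(C\beta)^{\max(j,1)}$ along the $j$-th image of the leaf.

Let $w_j$ be the vectors along the orbit of $(t,0)$, and $\tilde w_j$ those along the orbit of another point of the leaf. Then
\[
|\det(w_{j+1},\tilde w_{j+1})|\le C\beta\,|\det(w_j,\tilde w_j)|+C^{j+1}(C\beta)^{\max(j,1)} .
\]
Hence for $j\le n$ the lines spanned by $w_j$ and $\tilde w_j$ make an angle at most $(C\beta)^{\max(j-1,1)}$. Since $\|w_{j+1}\|/\|w_j\|\ge C^{-j-1}$, we obtain
\[
\frac{\|\tilde w_{j+1}\|}{\|\tilde w_j\|}\ge\big(1-(C\beta)^{\max(j-1,1)}\big)\frac{\|w_{j+1}\|}{\|w_j\|}\qquad\text{for }j\le n .
\]
None of the constants depends on $n$. Multiplying these inequalities gives $\|\tilde w_{n+1}\|\ge\frac12\|w_{n+1}\|\ge\kappa^{n+1}$. So~\eqref{e_contr} holds for all $n$.\qed

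\subsection{Proof of Lemma~\ref{l_thin}}
Consider an orbit segment of length $sn$ which follows the itinerary given by the first $n$ symbols of $\bi$, together with a horizontal vector. Attach to it the number
\[
|\det Dg^{sn}|\cdot|\xi_0/\xi_{sn}| .
\]
For two such segments, the positions and the slopes at the $j$-th return differ by at most $C(2^{-j}+2^{j-n})$, by uniform hyperbolicity. The derivative of $\log|\det Dg|$ is bounded by $A$. So these numbers are comparable, uniformly in $n$ and $\beta$. Let $\Pi_n$ be the number attached to the backward orbit of a fixed point of $\gamma_\bi$, with its tangent vector. The bounds on $\Pi_{n+1}/\Pi_n$ follow from $\beta^2/A\le|\det Dg|\le C\beta$.

Assume first that $n=0$. The preimages of $\gamma_\bi$ and $\gamma_\bj$ under $g^s$ lie near $J_0\times\{0\}$ and $J_1\times\{0\}$, at distance at least $c$ from each other. Since $g$ is injective and $\|(Dg)^{-1}\|\le C\beta^{-2}$ on $B$, we get $|\gamma_\bi-\gamma_\bj|\ge c\beta^{2s}$. The upper bound is trivial.

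In general, $\gamma_\bi$ and $\gamma_\bj$ are obtained by the same $n$ graph transforms from two curves $\gamma_{\bi'}$, $\gamma_{\bj'}$ with distinct first symbols. Join these by the flat curves $(1-u)\gamma_{\bi'}+u\gamma_{\bj'}$, $0\le u\le1$. The vertical speed of the image graph with respect to $u$ is
\[
(\gamma_{\bj'}-\gamma_{\bi'})\cdot\det Dg^{sn}\cdot\xi_0/\xi_{sn},
\]
evaluated at the preimage. It has constant sign, and its modulus lies between $c\beta^{2s}\Pi_n$ and $C\Pi_n$. It remains to integrate over $u$.\qed

\begin{thebibliography}{KLS10}

\bibitem[AM05]{AM05} A.~Avila and C.~G. Moreira, \emph{Statistical properties of unimodal maps: the quadratic family}, Ann. of Math. \textbf{161} (2005).

\bibitem[BC91]{BC91} M.~Benedicks and L.~Carleson, \emph{The dynamics of the H\'enon map}, Ann. of Math. \textbf{133} (1991).

\bibitem[BP18]{BP} M.~Benedicks and L.~Palmisano, \emph{Coexistence phenomena in the H\'enon family}, arXiv:1811.00517.

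\bibitem[BDS14]{BDS} P.~Berger and J.~De Simoi, \emph{On the Hausdorff dimension of Newhouse phenomena}, arXiv:1404.2308.

\bibitem[Du94]{Du94} P.~Duarte, \emph{Plenty of elliptic islands for the standard family of area preserving maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{11} (1994).

\bibitem[GS97]{GS97} J.~Graczyk and G.~\'Swi\c{a}tek, \emph{Generic hyperbolicity in the logistic family}, Ann. of Math. \textbf{146} (1997).

\bibitem[Ja81]{Ja81} M.~Jakobson, \emph{Absolutely continuous invariant measures for one-parameter families of one-dimensional maps}, Comm. Math. Phys. \textbf{81} (1981).

\bibitem[KLS10]{KLS10} S.~Kiriki, M.-C. Li and T.~Soma, \emph{Coexistence of invariant sets with and without SRB measures in H\'enon family}, Nonlinearity \textbf{23} (2010).

\bibitem[Le02]{Le02} G.~Levin, \emph{On an analytic approach to the Fatou conjecture}, Fund. Math. \textbf{171} (2002).

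\bibitem[Ly97]{Ly97} M.~Lyubich, \emph{Dynamics of quadratic polynomials I--II}, Acta Math. \textbf{178} (1997).

\bibitem[Ly02]{Ly02} M.~Lyubich, \emph{Almost every real quadratic map is either regular or stochastic}, Ann. of Math. \textbf{156} (2002).

\bibitem[MS93]{MS93} W.~de Melo and S.~van Strien, \emph{One-dimensional dynamics}, Springer, 1993.

\bibitem[MV93]{MV93} L.~Mora and M.~Viana, \emph{Abundance of strange attractors}, Acta Math. \textbf{171} (1993).

\bibitem[MY10]{MY10} C.~G. Moreira and J.-C. Yoccoz, \emph{Tangences homoclines stables pour des ensembles hyperboliques de grande dimension fractale}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{43} (2010).

\bibitem[Ne70]{Ne70} S.~Newhouse, \emph{Nondensity of Axiom A(a) on $S^2$}, Proc. Sympos. Pure Math. \textbf{14} (1970).

\bibitem[Ne74]{Ne74} S.~Newhouse, \emph{Diffeomorphisms with infinitely many sinks}, Topology \textbf{13} (1974).

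\bibitem[Ne79]{Ne79} S.~Newhouse, \emph{The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms}, Publ. Math. IH\'ES \textbf{50} (1979).

\bibitem[NS98]{NS98} T.~Nowicki and D.~Sands, \emph{Non-uniform hyperbolicity and universal bounds for $S$-unimodal maps}, Invent. Math. \textbf{132} (1998).

\bibitem[Pa00]{Pa00} J.~Palis, \emph{A global view of dynamics and a conjecture on the denseness of finitude of attractors}, Ast\'erisque \textbf{261} (2000).

\bibitem[PT93]{PT93} J.~Palis and F.~Takens, \emph{Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations}, Cambridge University Press, 1993.

\bibitem[PY94]{PY94} J.~Palis and J.-C. Yoccoz, \emph{Homoclinic tangencies for hyperbolic sets of large Hausdorff dimension}, Acta Math. \textbf{172} (1994).

\bibitem[PS00]{PS00} E.~Pujals and M.~Sambarino, \emph{Homoclinic tangencies and hyperbolicity for surface diffeomorphisms}, Ann. of Math. \textbf{151} (2000).

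\bibitem[Ro83]{Ro83} C.~Robinson, \emph{Bifurcation to infinitely many sinks}, Comm. Math. Phys. \textbf{90} (1983).

\bibitem[Sc66]{Sc66} W.~M. Schmidt, \emph{On badly approximable numbers and certain games}, Trans. Amer. Math. Soc. \textbf{123} (1966).

\bibitem[Ts93]{Ts93} M.~Tsujii, \emph{Positive Lyapunov exponents in families of one dimensional dynamical systems}, Invent. Math. \textbf{111} (1993).

\bibitem[Ur95]{Ur95} R.~Ures, \emph{On the approximation of H\'enon-like attractors by homoclinic tangencies}, Ergodic Theory Dynam. Systems \textbf{15} (1995).

\bibitem[WY01]{WY01} Q.~Wang and L.-S. Young, \emph{Strange attractors with one direction of instability}, Comm. Math. Phys. \textbf{218} (2001).

\end{thebibliography}

\end{document}
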